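\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{algorithm}[definition]{Algorithm}
\newtheorem{fact}[definition]{Fact}

\DeclareMathOperator{\pr}{\mathbb P}
\DeclareMathOperator{\val}{val}
\newcommand\Erw{\mathbb{E}}
\newcommand\vphi{\boldsymbol{\varPhi}}
\newcommand\vbin{\boldsymbol{\varPhi}_{\mathrm{bin}}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cK{\mathcal{K}}
\newcommand\cS{\mathcal{S}}
\newcommand\cX{\mathcal{X}}
\newcommand\dd{\mathsf{d}}
\newcommand\pp{\mathsf{p}}
\newcommand\cdcl{\textnormal{\texttt{CDCL}}}

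\begin{document}
\title{Analysing Conflict-Driven Clause Learning on Satisfiable Random Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large $k$, a random $k$-SAT formula with $n$ variables and $m$ clauses is satisfiable with high probability up to $m/n\sim2^k\ln2$, and it can be solved in polynomial time up to $m/n\sim2^k\ln k/k$. The dominant method of practical SAT solving is \emph{conflict-driven clause learning}. Resolution lower bounds show that this method is slow on unsatisfiable random formulas, but they do not bound the time it needs to find a solution. We prove that clause learning with random polarities needs exponential time as soon as $m/n\geq C2^k/k$, where $C$ is an absolute constant. This holds for every learning scheme, every restart policy and every rule for selecting variables, even a computationally unbounded one. The density is optimal up to the value of $C$. For a fixed polarity we obtain an exponential lower bound from $m/n=50\cdot2^k\ln^2k/k$ on.
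\end{abstract}

\maketitle

\section{Introduction}

Random formulas are a standard source of hard inputs for SAT solvers. Fix a clause length $k\geq3$ and a density $r>0$, and put $m=\lceil rn\rceil$. We write $\vphi$ for a set of $m$ clauses drawn uniformly without replacement from the $2^k\binom nk$ clauses on $k$ distinct variables from $V=\{x_1,\ldots,x_n\}$. An event holds \emph{with high probability} (w.h.p.) if its probability is $1-o(1)$ as $n\to\infty$ with $k$ and $r$ fixed.

For large $k$ three densities stand out. The formula is satisfiable w.h.p.\ up to $r=2^k\ln2-O(1)$ \cite{AchPer,DSS}. The algorithm \texttt{Fix} finds a solution in polynomial time up to $r\sim2^k\ln k/k$ \cite{Fix}. The heuristic \texttt{UnitClause}, which satisfies a unit clause if there is one and otherwise gives a random variable a random value, succeeds with non-vanishing probability up to $r\sim(e/2)2^k/k$ \cite{ChaoFranco}.

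The solvers that are used in applications are based on \emph{conflict-driven clause learning} (\cdcl) \cite{MiniSat,GRASP,Chaff}. They add four mechanisms to \texttt{UnitClause}: they learn new clauses from contradictions, they jump back over several decisions at once, they restart while keeping what they have learned, and they select variables according to the whole history of the search. On an unsatisfiable input such a solver produces a resolution refutation \cite{BKS}, so it needs exponential time on unsatisfiable random formulas \cite{CS}. On a satisfiable input it does not have to refute anything. The question is therefore how far these four mechanisms carry the search into the satisfiable phase.

We answer this question, up to a constant factor in the density, for solvers with \emph{random polarity}. These choose their decision variables as they like and draw the value of each by a fair coin. All other choices may depend on the formula and on the past in any way, at no computational cost. Section~\ref{sec_alg} contains the definition.

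\begin{theorem}\label{thm_main}
There are absolute constants $C,c>0$ such that for all $k,r$ with $C2^k/k\leq r\leq2^k\ln2$ the following holds w.h.p. Every \cdcl\ solver with random polarity finds a satisfying assignment of $\vphi$ within $\exp(cn/k^2)$ steps with probability at most $\exp(-n/k)$.
\end{theorem}

Here the last probability refers to the coins of the solver, and the solver may be chosen after the formula. Since \texttt{UnitClause} is itself a solver with random polarity, the order $2^k/k$ cannot be improved. Thus learning, backjumping, restarts and a perfect choice of variables together gain at most a constant factor over \texttt{UnitClause}. In particular, between $C2^k/k$ and $(1-o_k(1))2^k\ln k/k$ all these solvers need exponential time on formulas that \texttt{Fix} solves in polynomial time.

The other classical polarity rule sets every decision variable to false.

\begin{theorem}\label{thm_fixed}
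There are absolute constants $k_0,c>0$ such that for all $k\geq k_0$ and $50\cdot2^k\ln^2k/k\leq r\leq2^k\ln2$, w.h.p.\ no \cdcl\ solver with fixed polarity finds a satisfying assignment of $\vphi$ within $\exp(cn/k^2)$ steps.
\end{theorem}

The constant $C$ is large, so the theorems say nothing about small $k$. They also do not cover the popular polarity rule called phase saving \cite{PD}. As we explain in Section~\ref{sec_alg}, no lower bound of the present generality can hold for that rule.

The plan of the proof comes from Hetterich's analysis of Survey Propagation Guided Decimation \cite{Het}, which builds on Coja-Oghlan's analysis of Belief Propagation Guided Decimation \cite{BP}. These papers show that a formula decimated by \emph{fair coins} is quasirandom with overwhelming probability, and that on a quasirandom formula the algorithm can hardly deviate from fair coins. Its output then has too much entropy to hit the exponentially small fraction of satisfying assignments. In both papers the variables are assigned once, in an order that does not depend on the formula. Our main work is to carry out the plan for an adversarial order and for a search that revises its decisions.

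The closest earlier lower bounds concern DPLL, that is, backtracking without learning or restarts. Achlioptas, Beame and Molloy \cite{ABM} proved that DPLL with certain simple branching rules takes exponential time from a density of order $2^k/k$ on; see \cite{AMM} for $k=3$. They trace the first descent of the algorithm to an unsatisfiable subformula that is hard for resolution. This needs a branching rule that keeps the subformula random, and it needs the solver to stay in that subformula. Alekhnovich, Hirsch and Itsykson \cite{AHI} introduced DPLL with unrestricted variable selection and random values under the name \emph{drunk} algorithms, and proved lower bounds on specially constructed satisfiable formulas. Li, Fleming, Vinyals, Pitassi and Ganesh \cite{LFVPG} used constructed formulas to separate drunk \cdcl\ with and without restarts. Further negative results on satisfiable random instances concern sequential local algorithms for $k$-NAESAT \cite{GS} and \texttt{Walksat} \cite{CHH}, at densities of order $2^k\ln^2k/k$, and low degree polynomials \cite{BH}, at densities of order $2^k\ln k/k$. None of these results applies to \cdcl. We know of no earlier superpolynomial lower bound on satisfiable random formulas for a solver that combines learning, restarts and history-dependent branching.

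\section{The \cdcl\ algorithm}\label{sec_alg}

We follow the rule-based description of Nieuwenhuis, Oliveras and Tinelli \cite{NOT}, with learning carried out by resolution. A \emph{string} is a sequence of literals on distinct variables. We identify it with the partial assignment that makes these literals true. A clause is \emph{unit on $\ell$} under a string if it contains the literal $\ell$, the variable of $\ell$ is unassigned, and all its other literals are false.

The solver maintains a database of clauses and a string, called the \emph{trail}. Each literal of the trail carries a mark $\dd$ (decided) or $\pp$ (propagated).

\begin{algorithm}\upshape
\cdcl$(\varPhi)$. Start with the database $\varPhi$ and the empty trail. Until the trail assigns all variables and satisfies $\varPhi$, perform one of the following steps.
\begin{description}
\item[Decide] Select an unassigned variable $x$. Then append $x$ or $\neg x$ with mark $\dd$, as the polarity rule dictates.
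\item[Propagate] If a database clause is unit on $\ell$ under the trail, append $\ell$ with mark $\pp$.
\item[Backjump] Select a literal with mark $\dd$, and let $\lambda$ be the part of the trail before it. If a database clause is unit on $\ell$ under $\lambda$, replace the trail by $\lambda$ followed by $\ell$ with mark $\pp$.
\item[Learn] Add a resolvent of two database clauses to the database.
\item[Forget] Delete a learned clause.
\item[Restart] Empty the trail.
\end{description}
\end{algorithm}

A \emph{solver} is any rule, possibly randomised, that selects the next step as a function of $\varPhi$ and the past. Under \emph{random polarity} the sign in a Decide step is given by a fresh fair coin, tossed after $x$ has been selected. Under \emph{fixed polarity} the step always appends $\neg x$.

The usual conflict analysis, including clause minimisation, consists of polynomially many resolution steps \cite{BKS}. Hence, up to a polynomial factor in the running time, the definition covers the standard learning schemes, activity-based branching such as VSIDS \cite{Chaff}, and all schedules for restarts and clause deletion. It does not cover simplifications that merely preserve satisfiability, such as variable elimination or the pure literal rule.

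Some restriction on polarities is unavoidable if the selection of variables is free. Consider phase saving, where a decision gives a variable the value it had last. Fix a solution $\sigma$. If the saved values violate a clause, pick a literal $\ell$ of that clause that is true under $\sigma$. Restart, decide the other $k-1$ variables of the clause, and propagate $\ell$. This moves the saved values one step closer to $\sigma$, so an unrestricted solver succeeds in $O(kn)$ steps. Similarly, a solver that could withdraw its last decision at will could repeat each coin toss until it liked the outcome. The behaviour of phase saving under a specific branching rule remains open.

\section{Proof of Theorem~\ref{thm_main}}

A solver reads the entire formula and runs for exponentially many steps, so we cannot expose the formula along with the search. We compare the solver with a simpler process in which every value is a coin toss and nothing is ever undone.

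A \emph{strategy} assigns to each string of length less than $n$ a variable that does not occur in it. Given a uniformly random assignment $\sigma$, the strategy \emph{reveals} a string of length $n$: it repeatedly selects a variable and appends the literal of that variable that is true under $\sigma$. For a set $\cB$ of strings let
\[
\val(\cB)=\max_{\text{strategies}}\pr_\sigma[\text{some prefix of the revealed string lies in }\cB].
\]
Our sets $\cB$ will depend on the formula, and so will the best strategy.

\emph{From now on we write $\nu=n/k$ and $\rho=kr/2^k$. We assume that $C\leq\rho\leq k$ for a sufficiently large absolute constant $C$, and that $n$ is large in terms of $k$. We let $T=\exp(cn/k^2)$ for a sufficiently small absolute constant $c>0$.}

\subsection{Bounding the loss of entropy}

A \emph{run} is a maximal part of the execution without a restart. The \emph{word} of a trail is the sequence of its marks. For a word $\omega$ let $|\omega|_\pp$ be the number of letters $\pp$ in it. The first proposition says that a trail with few propagated literals is almost as random as a revealed string, however much backjumping has preceded it.

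\begin{proposition}\label{prop_entropy}
Fix a formula, a solver with random polarity, a word $\omega$ and a set $\cB$ of strings. Given the history up to the start of a run, the probability that this run contains a trail that has word $\omega$ and lies in $\cB$ is at most $2^{|\omega|_\pp}\val(\cB)$.
\end{proposition}

We count propagated literals on a sequence of scales. Let $X_0=k$ and $X_j=X_{j-1}^{1/10}$, and let $J$ be the least index with $X_J\leq\sqrt\rho$. Then $J\geq1$ and
\begin{equation}\label{eq_scales}
X_j\geq\rho^{1/20}\geq C^{1/20}\qquad(0\leq j\leq J).
\end{equation}
Thus every $X_j$ exceeds any absolute constant that we need. Put
\[
N_j=\lfloor X_j\nu\rfloor,\qquad s_j=X_j^{-0.2}\nu .
\]
For $1\leq j\leq J$, \emph{stage $j$} consists of the positions $n-N_{j-1}+1,\ldots,n-N_j$ of a string. A word is \emph{light} if its length is at most $n-N_J$ and it has at most $s_j+1$ letters $\pp$ in stage $j$, for each $j$.

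\begin{lemma}\label{lem_words}
We have $\sum_{\omega\text{ light}}2^{|\omega|_\pp}\leq e^{\nu}$.
\end{lemma}

Next we describe the structure that many propagations require. A literal is \emph{outside} a set $W$ of variables if its variable is not in $W$. Let $\lambda$ be a string whose last position lies in stage $j$, and let $S$ be the set of the $N_{j-1}$ variables that $\lambda$ does not assign before that stage. We call $\lambda$ \emph{knotted} in $\varPhi$ if there is a set $W\subset S$ with $|W|\leq X_j^{0.2}\nu$ such that more than $s_j$ clauses of $\varPhi$ have all their literals outside $W$ false under $\lambda$. Let $\cK(\varPhi)$ be the set of knotted strings. Further, let $\cX(\varPhi)$ be the set of strings of length $n-N_J$ that extend to a satisfying assignment.

\begin{proposition}\label{prop_knot}
If a solver succeeds on a $k$-CNF $\varPhi$ with $m$ clauses within $T$ steps, then its final trail has a prefix with a light word that lies in $\cK(\varPhi)\cup\cX(\varPhi)$.
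\end{proposition}

The central estimate is that no strategy is likely to produce a knotted string.

\begin{proposition}\label{prop_rare}
W.h.p.\ we have $\val(\cK(\vphi))\leq e^{-5\nu}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Let $\cS(\vphi)$ be the set of satisfying assignments. We have $\Erw|\cS(\vphi)|\leq2^n(1-2^{-k})^m\leq2^ne^{-\rho\nu}$, so w.h.p.\ $|\cS(\vphi)|\leq2^ne^{(1-\rho)\nu}$. Given that a strategy has revealed a string from $\cX(\vphi)$, the uniform assignment $\sigma$ is satisfying with probability at least $2^{-N_J}$. Hence w.h.p.
\[
\val(\cX(\vphi))\leq2^{N_J-n}|\cS(\vphi)|\leq\exp\big((\sqrt\rho+1-\rho)\nu\big)\leq e^{-5\nu}.
\]
By Proposition~\ref{prop_rare}, the set $\cB=\cK(\vphi)\cup\cX(\vphi)$ satisfies $\val(\cB)\leq2e^{-5\nu}$ w.h.p. Fix such a formula and any solver with random polarity. By Proposition~\ref{prop_entropy} and Lemma~\ref{lem_words}, each run contains a trail in $\cB$ with a light word with probability at most $2e^{-4\nu}$.

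Within a run, every change of the trail appends one literal to a prefix of the previous trail. So every prefix of the final trail has been the trail at some time during the last run. There are at most $T+1\leq e^\nu$ runs, and Proposition~\ref{prop_knot} bounds the success probability by $2e^{-3\nu}\leq e^{-n/k}$.
\end{proof}

\subsection{Tracing an adaptive order}

It remains to establish Proposition~\ref{prop_rare}. For an order that does not depend on the formula a first moment computation would do. A strategy, however, can end stage $j$ with any of $\binom n{N_j}$ sets of unassigned variables, and a union bound over these is too expensive. We proceed one stage at a time instead. We define a quasirandomness property, show that $\vphi$ has it initially, and show that each stage is very likely to preserve it.

A partial assignment $\pi$ has \emph{level $j$} if its set $S(\pi)$ of unassigned variables has size $N_j$. A clause is \emph{alive} at $\pi$ if none of its literals is true under $\pi$. A \emph{formula} is now any set of $k$-clauses on $V$.

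\subsubsection{Atypical formulas}\label{sec_atypical}

For each $\pi$ of level $0,\ldots,J$ we define a family $\cD(\pi)$ of formulas, by downward induction on the level. Informally, $\cD(\pi)$ contains the formulas on which the remaining stages could go wrong in many disjoint ways. At level $J$ we set $\cD(\pi)=\emptyset$.

Let $\pi$ have level $j-1$, where $1\leq j\leq J$, and abbreviate
\begin{equation}\label{eq_abbr}
\begin{gathered}
S=S(\pi),\qquad X=X_j,\qquad Y=X_{j-1}=X^{10},\qquad t=\lfloor X^{0.8}\rfloor,\\
A=e^{X^2}\nu,\qquad M=\lceil Y^2\rceil,\qquad\delta=\exp(-X^{0.2}\nu).
\end{gathered}
\end{equation}
Let $\sigma$ be an assignment that extends $\pi$. In the following list ``true'' means true under $\sigma$, and only clauses that are alive at $\pi$ are counted. The \emph{elementary events} of $(\pi,\sigma)$ are the following properties of a formula $\varPsi$, one for each choice of the indicated subsets of $S$.
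\begin{itemize}
\item[\textbf{E1}] For $|U|\leq2X\nu$: more than $A$ clauses of $\varPsi$ have at most $X$ true literals outside $U$.
\item[\textbf{E2}] For $|R|\leq X^{0.2}\nu$ and $|S'|=N_j$: at least $X^2\nu$ clauses of $\varPsi$ have at most $t$ true literals outside $R$ and at most $t$ variables in $S'\setminus R$.
\item[\textbf{E3}] For $|Z|\leq2X^{0.3}\nu$: at least $s_j/2$ clauses of $\varPsi$ have at most $X^{0.6}$ true literals outside $Z$ and at least $t/2$ variables in $Z$.
\item[\textbf{E4}] For $|S'|=N_j$: we have $\varPsi\in\cD(\pi')$, where $\pi'$ is the restriction of $\sigma$ to $V\setminus S'$.
\end{itemize}
Let $\cE(\pi,\sigma)$ be the union of all these events. Finally, let $\sigma_1,\ldots,\sigma_M$ be independent uniformly random extensions of $\pi$. We declare that $\varPsi\in\cD(\pi)$ if
\begin{equation}\label{eq_D}
\pr_{\sigma_1,\ldots,\sigma_M}\big[\text{there are pairwise disjoint }\varPsi_1,\ldots,\varPsi_M\subset\varPsi\text{ with }\varPsi_i\in\cE(\pi,\sigma_i)\text{ for all }i\big]\geq\delta^{2M}.
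\end{equation}
By induction, the elementary events and $\cD(\pi)$ are closed under adding clauses, and they depend only on the clauses that are alive at $\pi$.

Asking for $M$ disjoint witnesses makes $\cD(\pi)$ so unlikely that we can afford a union bound over the choices of the preceding stage. The idea of trading disjoint witnesses against a few deletions is familiar from upper tail estimates \cite{JR}.

\subsubsection{Quasirandomness}

Let $u_j=\sum_{i<j}s_i$. Thus $u_0=0$, and since $s_i\geq2s_{i-1}$ we have
\begin{equation}\label{eq_u}
u_j\leq2s_{j-1}=2X_j^{-2}\nu\qquad(1\leq j\leq J).
\end{equation}

\begin{definition}
Let $\pi$ have level $j$. A formula $\varPhi$ is \emph{$\pi$-quasirandom} if it has the following two properties.
\begin{itemize}
\item[\textbf{\emph{Q1}}] For each $R\subset S(\pi)$ with $|R|\leq X_j^{0.2}\nu$, at most $s_j$ clauses of $\varPhi$ are alive at $\pi$ and have at most $X_j^{0.6}$ variables in $S(\pi)\setminus R$.
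\item[\textbf{\emph{Q2}}] There is a set $\varGamma$ of at most $u_j$ clauses such that $\varPhi\setminus\varGamma\notin\cD(\pi)$.
\end{itemize}
\end{definition}

Condition \textbf{Q1} says that almost all remaining clauses are long, and stay long if a small set of variables is ignored. Condition \textbf{Q2} says that, up to a few clauses, the formula is typical as far as the later stages are concerned.

\begin{proposition}\label{prop_start}
W.h.p.\ $\vphi$ is $\pi_0$-quasirandom, where $\pi_0$ is the empty assignment.
\end{proposition}

\subsubsection{The induction}

The next statement concerns a fixed formula. The only randomness in it is that of $\sigma$.

\begin{proposition}\label{prop_step}
Let $1\leq j\leq J$, let $\pi$ have level $j-1$, and let $\varPhi$ be $\pi$-quasirandom. Let any strategy reveal a uniformly random extension $\sigma$ of $\pi$, and let $\pi'$ be the partial assignment at the end of stage $j$. With probability at least $1-2\exp(-X_j^{0.2}\nu)$ both of the following hold.
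\begin{itemize}
\item[(i)] For each $R\subset S(\pi)$ with $|R|\leq X_j^{0.2}\nu$, at most $s_j$ clauses of $\varPhi$ have no literal outside $R$ that is true under $\pi'$ and have at most $X_j^{0.6}$ variables in $S(\pi')\setminus R$.
\item[(ii)] $\varPhi$ is $\pi'$-quasirandom.
\end{itemize}
\end{proposition}

The two conditions sustain each other. By \textbf{Q1}, independent extensions of $\pi$ come close to violating essentially disjoint sets of clauses. Together with \textbf{Q2} this rules out the elementary events, up to a few clauses. In particular only $O(X^2\nu)$ clauses shrink to length $t$. To shrink much further, a clause must lose a long series of coin tosses that the strategy cannot foresee. This restores \textbf{Q1}.

\begin{proof}[Proof of Proposition~\ref{prop_rare}]
By Proposition~\ref{prop_start} we may fix a $\pi_0$-quasirandom formula. Fix a strategy and apply Proposition~\ref{prop_step} for $j=1,\ldots,J$, each time conditioning on the string revealed so far. With probability at least $1-2\sum_{j=1}^J\exp(-X_j^{0.2}\nu)\geq1-e^{-5\nu}$, statement (i) holds in every stage. A knotted prefix that ends in stage $j$ would violate (i) for $R=W$.
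\end{proof}

The remaining proofs, and that of Theorem~\ref{thm_fixed}, are in the appendix.

\appendix

\section{Details of the proofs}

\subsection{Preliminaries and notation}

All constants hidden by $O(\cdot)$ are absolute. We use two standard bounds \cite{JLR}. An $N$-element set has at most $(eN/y)^y$ subsets of size at most $y$, for $0<y\leq N$. A binomial variable $B$ with mean at most $\mu$ satisfies
\begin{equation}\label{eq_chernoff}
\pr[B\geq y]\leq(e\mu/y)^y\qquad(y\geq\mu).
\end{equation}

Let $\vbin$ contain each possible clause independently with probability $p=m/(2^k\binom nk)$. It has exactly $m$ clauses with probability at least of order $m^{-1/2}$, and given this event it is distributed as $\vphi$. Hence an event whose probability for $\vbin$ is exponentially small in $n$ fails for $\vphi$ w.h.p.

\begin{lemma}\label{lem_mean}
Let $\gamma$ assign a non-negative weight to each literal, and let $G$ be the sum of all $2n$ weights. Let $\cF$ be a set of clauses such that $\prod_{\ell\in K}\gamma(\ell)\geq\eta>0$ for all $K\in\cF$. Then
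\[
\Erw|\vbin\cap\cF|\leq2\rho\nu\,\eta^{-1}\exp\big((G-n)/\nu\big).
\]
\end{lemma}
\begin{proof}
We have $\eta|\cF|\leq G^k/k!$, and $pn^k/k!=(1+o(1))m2^{-k}\leq2\rho\nu$. Finally, $(G/n)^k\leq\exp(k(G-n)/n)$.
\end{proof}

We quote two theorems. The \emph{width} of a resolution refutation is the size of its largest clause.

\begin{fact}[Ben-Sasson and Wigderson \cite{BSW}]\label{fact_bsw}
If a CNF with at most $n$ variables and clauses of size at most $k$ has a resolution refutation with at most $L$ clauses, then it has one of width at most $k+O(\sqrt{n\ln L})$.
\end{fact}

\begin{fact}[van den Berg and Kesten \cite{BK}]\label{fact_bk}
Let $\cE_1,\ldots,\cE_M$ be families of formulas that are closed under adding clauses. The probability that $\vbin$ has pairwise disjoint subsets $\varPsi_1\in\cE_1,\ldots,\varPsi_M\in\cE_M$ is at most $\prod_{i}\pr[\vbin\in\cE_i]$.
\end{fact}

We also need the following known form of Tarsi's lemma \cite{AL}. We include the short proof.

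\begin{lemma}\label{lem_tarsi}
In a minimally unsatisfiable family of clauses, every non-empty set $W$ of occurring variables meets more than $|W|$ clauses. In particular, the family has fewer variables than clauses.
\end{lemma}
\begin{proof}
Let $W$ be a minimal counterexample and let $\cA$ be the set of clauses that meet it, so $|\cA|\leq|W|$. Every non-empty proper subset $W'$ of $W$ meets more than $|W'|$ clauses, and every variable meets at least one. Thus $|\cA|=|W|$, and Hall's theorem gives a perfect matching between $W$ and $\cA$. Satisfy each clause of $\cA$ by means of its partner. The other clauses avoid $W$ and form a proper subfamily, so they can be satisfied as well. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_entropy} and Lemma~\ref{lem_words}}

The first proof combines the termination argument of \cite{NOT} with the principle, used in \cite{PPSZ}, that a forced value saves at most one coin toss.

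\begin{proof}[Proof of Proposition~\ref{prop_entropy}]
Order the words lexicographically, with $\dd<\pp$ and with each word preceding its proper extensions. Decide and Propagate extend the word of the trail. Backjump replaces a word $\alpha\dd\beta$ by $\alpha\pp$. So within a run each change of the trail strictly increases its word, and every word belongs to at most one trail of the run. Moreover, every prefix of a trail of the run, with its marks, is itself a trail of the run.

Let $\omega=\omega_1\cdots\omega_h$. For a string $\lambda$ of length $h$ let $f(\lambda)=1$ if $\lambda\in\cB$, and $f(\lambda)=0$ otherwise. For shorter strings let
\[
f(\lambda)=\max_{x\text{ unassigned}}\tfrac12\big(f(\lambda,x)+f(\lambda,\neg x)\big).
\]
The maximisers define a strategy, so $f(\emptyset)\leq\val(\cB)$. Let $F_i$ be the value of $f$ at the trail with word $\omega_1\cdots\omega_i$, and let $F_i=0$ if the run has no such trail.

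If $\omega_{i+1}=\pp$, then $F_{i+1}\leq2F_i$, because $f(\lambda,\ell)\leq2f(\lambda)$ for every $\ell$. If $\omega_{i+1}=\dd$, then the word $\omega_1\cdots\omega_{i+1}$ can only arise from a Decide step applied to the trail with word $\omega_1\cdots\omega_i$. There is at most one such step, and its coin is fair given everything that precedes it. Hence $\Erw F_{i+1}\leq\Erw F_i$. The probability in question is $\Erw F_h\leq2^{|\omega|_\pp}f(\emptyset)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_words}]
There are at most $n+1$ lengths, and stage $j$ has at most $N_{j-1}\leq X_j^{10}\nu$ positions. The sum is therefore at most
\[
(n+1)\prod_{j=1}^J\big(2eX_j^{10.2}\big)^{s_j+1}\leq\exp\Big(o(n)+11\nu\sum_{j=1}^JX_j^{-0.2}\ln X_j\Big).
\]
Since $X_j=X_J^{10^{J-j}}$ and $X_J$ is large, the last sum is less than $1/22$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_knot}}

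Restricting a formula by a string means deleting the satisfied clauses and the false literals. We identify each restricted clause with the clause it comes from. Position $i$ of a string $(\ell_1,\ldots,\ell_h)$ is \emph{forced} if the restriction of $\varPhi$ by $(\ell_1,\ldots,\ell_{i-1},\neg\ell_i)$ has a resolution refutation of width at most $\nu$.

\begin{lemma}\label{lem_forced}
During the first $T$ steps of any solver, every position of the trail with mark $\pp$ is forced.
\end{lemma}
\begin{proof}
When $\ell_i$ was appended, some database clause was unit on $\ell_i$ under $(\ell_1,\ldots,\ell_{i-1})$. This clause has a resolution derivation from $\varPhi$ with at most $m+T$ clauses, and $(\ell_1,\ldots,\ell_{i-1},\neg\ell_i)$ falsifies it. Restricting the derivation gives a refutation of the restricted formula that is no longer. By Fact~\ref{fact_bsw} there is a refutation of width $k+O(\sqrt c\,n/k)\leq\nu$.
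\end{proof}

\begin{lemma}\label{lem_knot}
Let $\lambda=(\ell_1,\ldots,\ell_h)$ extend to a satisfying assignment $\sigma$ of $\varPhi$. Let $0\leq g<h$, let $S$ be the set of variables that do not occur in $\ell_1,\ldots,\ell_g$, and let $s\geq1$. Suppose that more than $s$ of the positions $g+1,\ldots,h$ are forced. Then there is a set $W\subset S$ with $|W|\leq2s+\nu$ such that more than $s$ clauses of $\varPhi$ have all their literals outside $W$ false under $\lambda$.
\end{lemma}
\begin{proof}
Let $I$ be the set of forced positions beyond $g$. For $i\in I$ let $y_i$ be the variable of $\ell_i$, and let $\varPhi_i$ be the restriction of $\varPhi$ by $(\ell_1,\ldots,\ell_{i-1},\neg\ell_i)$. We distinguish two cases.

\smallskip\noindent\textbf{Case 1: for some $i\in I$, every unsatisfiable subfamily of $\varPhi_i$ has more than $s$ clauses.}
As in \cite{BSW}, for a clause $K$ let $\mu(K)$ be the least size of a subfamily of $\varPhi_i$ that implies $K$. Consider a refutation of $\varPhi_i$ of width at most $\nu$. Its initial clauses have $\mu\leq1$, its empty clause has $\mu>s$, and $\mu$ is subadditive under resolution. So the refutation contains a clause $K$ with $s<\mu(K)\leq2s$.

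Let $\cA\subset\varPhi_i$ be a smallest family that implies $K$. Setting the literals of $K$ to false turns $\cA$ into a minimally unsatisfiable family of $|\cA|$ clauses. By Lemma~\ref{lem_tarsi}, $\cA$ has at most $|K|+|\cA|-1$ variables. Let $W$ consist of these variables and $y_i$. Then $W\subset S$ and $|W|\leq\nu+2s$. In the original clauses of $\cA$, all literals outside $W$ are false under $\lambda$.

\smallskip\noindent\textbf{Case 2: each $\varPhi_i$ has a minimally unsatisfiable subfamily $\cA_i$ with at most $s$ clauses.}
Let $W_i\subset S$ be the set of variables of the original clauses of $\cA_i$ that do not occur in $\ell_1,\ldots,\ell_{i-1}$. All literals of these clauses outside $W_i$ are false under $\lambda$.

Flipping $y_i$ in $\sigma$ gives an extension of $(\ell_1,\ldots,\ell_{i-1},\neg\ell_i)$, which must violate a clause $K_i\in\cA_i$. Thus $\ell_i$ is the only literal of $K_i$ that is true under $\sigma$. Consequently $y_i\in W_i$, and the clauses $K_i$, $i\in I$, are distinct. Furthermore,
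\begin{equation}\label{eq_hall}
\text{every }W'\subset W_i\text{ meets at least }|W'|\text{ clauses of }\cA_i.
\end{equation}
Indeed, the set $\{y_i\}$ meets $K_i$, and for any other non-empty $W'$ we can apply Lemma~\ref{lem_tarsi} to $W'\setminus\{y_i\}$.

Now form the unions $\cA$ of the $\cA_i$ and $W$ of the $W_i$, adding the indices $i\in I$ in increasing order. A variable that enters $W$ at index $i$ is unassigned at all earlier positions. So it occurs in no clause that is already in $\cA$, as otherwise it would have entered $W$ before. By \eqref{eq_hall}, each index contributes at least as many new clauses as new variables. Hence $|W|\leq|\cA|$ throughout. The clauses $K_i$ ensure that $|\cA|$ eventually exceeds $s$. When this first happens we have $|W|\leq|\cA|\leq2s$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_knot}]
If the final trail has at most $s_j$ marks $\pp$ in stage $j$ for every $j$, then its prefix of length $n-N_J$ has a light word and lies in $\cX(\varPhi)$. Otherwise let $\lambda$ be the shortest prefix with more than $s_j$ marks $\pp$ in some stage $j$. Its word is light and it ends in stage $j$. By Lemma~\ref{lem_forced} we may apply Lemma~\ref{lem_knot} with $g=n-N_{j-1}$ and $s=s_j$. Since $2s_j+\nu\leq3\nu\leq X_j^{0.2}\nu$, the string $\lambda$ is knotted.
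\end{proof}

\subsection{Proof of Proposition~\ref{prop_start}}

\subsubsection{Establishing Q1}

Fix $R\subset V$ with $|R|\leq k^{0.2}\nu$. Give weight $1$ to both literals of each variable in $R$, and weight $1/k$ to all other literals. Then $G\leq4k^{0.2}\nu$. By Lemma~\ref{lem_mean}, the expected number of clauses of $\vbin$ with at most $k^{0.6}$ variables outside $R$ is at most
\[
2\rho\nu\exp\big(k^{0.6}\ln k+4k^{0.2}-k\big)\leq e^{-k/2}\nu .
\]
By \eqref{eq_chernoff}, this number exceeds $s_0=k^{-0.2}\nu$ with probability at most $\exp(-k^{0.8}\nu/3)$. There are $\exp(O(k^{0.2}\ln k)\nu)$ sets $R$, so \textbf{Q1} fails with exponentially small probability.

\subsubsection{Establishing Q2}

Condition \textbf{Q2} for $\pi_0$ follows from the case $j=0$ of the next lemma, which thus completes the proof of Proposition~\ref{prop_start}.

\begin{lemma}\label{lem_D}
For every fixed $\pi$ of level $j$ we have $\pr[\vbin\in\cD(\pi)]\leq\exp(-X_j^2\nu)$.
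\end{lemma}
\begin{proof}
At level $J$ there is nothing to prove. Assume the bound at level $j$, let $\pi$ have level $j-1$, and use the notation \eqref{eq_abbr}. Fix an extension $\sigma$ of $\pi$. We claim that
\begin{equation}\label{eq_E}
\pr[\vbin\in\cE(\pi,\sigma)]\leq\exp(-X^{0.5}\nu).
\end{equation}
Recall that $\rho\leq X^{20}$ by \eqref{eq_scales} and that $|S|\leq Y\nu$. For $1\leq y\leq2X$, the set $S$ has $\exp(O(y\ln X)\nu)$ subsets of size at most $y\nu$. In each application of Lemma~\ref{lem_mean} below, the literals that are true under $\pi$ get weight $0$, and all literals that are not mentioned get weight $1$.

For \textbf{E1}, give weight $1/Y$ to the true literals on $S\setminus U$. Then $G-n\leq(1+2X)\nu$ and we may take $\eta=Y^{-X}$. The expected number of counted clauses is at most $\exp(O(X\ln X))\nu\leq A/e^2$. By \eqref{eq_chernoff} the event has probability at most $e^{-A}\leq\exp(-X^2\nu)$.

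For \textbf{E2}, give weight $1/Y$ to the true literals on $S\setminus R$ and weight $1/2$ to the false literals on $S'\setminus R$. Then
\[
G-n\leq\nu+|R|-\tfrac12|S'\setminus R|\leq-X\nu/3,
\]
and we may take $\eta=(2Y)^{-t}$. The expected number of counted clauses is at most $\exp(O(X^{0.8}\ln X)-X/3)\nu\leq\nu$. So the event has probability at most $\exp(-X^2\nu)$.

Each event \textbf{E4} has probability at most $\exp(-X^2\nu)$ by induction. The number of events of the types \textbf{E1}, \textbf{E2} and \textbf{E4} is $\exp(O(X\ln X)\nu)$, so their union has probability at most $\exp(-X^2\nu/2)$.

For \textbf{E3}, give weight $1/Y$ to the true literals on $S\setminus Z$ and weight $e^4$ to both literals of each variable in $Z$. Then $G-n\leq O(X^{0.3})\nu$ and we may take $\eta=Y^{-X^{0.6}}e^{2t}$. The expected number of counted clauses is at most $\exp(O(X^{0.6}\ln X)-2t)\nu\leq e^{-t}\nu$. Hence the event has probability at most
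\[
\big(2eX^{0.2}e^{-t}\big)^{s_j/2}\leq\exp(-X^{0.6}\nu/5).
\]
There are only $\exp(O(X^{0.3}\ln X)\nu)$ events of this type, and \eqref{eq_E} follows.

By Fact~\ref{fact_bk} and \eqref{eq_E}, the left side of \eqref{eq_D} with $\varPsi=\vbin$ has expectation at most $\exp(-MX^{0.5}\nu)$. Markov's inequality gives
\[
\pr[\vbin\in\cD(\pi)]\leq\exp\big(-M(X^{0.5}-2X^{0.2})\nu\big)\leq\exp(-Y^2\nu),
\]
which is the assertion at level $j-1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop_step}}

We begin with a lemma on coin tosses. Suppose that a strategy reveals uniformly random values of a set of variables. At any moment, based on the values revealed so far, we may announce \emph{tests}. A test is a set of literals on distinct variables that are still unrevealed. It \emph{passes} if at most $a$ of its literals turn out to be true. Tests may overlap, so many of them may pass together. The lemma says that this is due to a small set of variables.

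\begin{lemma}\label{lem_tests}
Let $z\geq h\geq\max\{8a,160\}$, and suppose that at most $(z/h)e^{h/40}$ tests are announced. With probability at least $1-e^{-z/16}$ there is a set $Z$ of fewer than $z$ variables such that every passing test has at most $h$ variables outside $Z$.
\end{lemma}
\begin{proof}
Let $q=\lceil z/h\rceil\leq2z/h$. Start with $Z=\emptyset$. As long as $|Z|<z$ and some passing test has more than $h$ variables outside $Z$, add its variables to $Z$. This produces the desired set unless there are at most $q$ passing tests that together contain at least $z$ variables.

Number the tests in the order of their announcement, and fix a set $Q$ of at most $q$ numbers. When a variable first appears in a test with a number in $Q$, call its literal in that test \emph{claimed}. A literal is claimed before its variable is revealed. Hence the truth values of the claimed literals, listed in the order in which they are revealed and padded with further coin tosses, are independent fair bits. If the tests in $Q$ pass and contain at least $z$ variables, then at most $qa\leq z/4$ of the first $\lceil z\rceil$ bits are true. By Hoeffding's inequality this has probability at most $e^{-z/8}$. The number of sets $Q$ is at most
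\[
\big(e^{1+h/40}\big)^q\leq\exp(2z/h+z/20)\leq e^{z/16},
\]
and the union bound completes the proof.
\end{proof}

For the rest of this section let $\varPhi$ and $\pi$ be as in Proposition~\ref{prop_step}, and use the notation \eqref{eq_abbr}. For $U\subset S$, call a clause \emph{$(\sigma,U)$-weak} if it is alive at $\pi$ and at most $X$ of its literals outside $U$ are true under $\sigma$.

\begin{lemma}\label{lem_overlap}
Fix $\cA\subset\varPhi$ with $|\cA|\leq M(A+1)$. With probability at least $1-\delta/2$, for every $U\subset S$ with $|U|\leq2X\nu$ at most $s_{j-1}$ clauses of $\cA$ are $(\sigma,U)$-weak.
\end{lemma}
\begin{proof}
Fix $U$. For each clause of $\cA$ that is alive at $\pi$, announce at the outset the test consisting of its literals on $S\setminus U$. Apply Lemma~\ref{lem_tests} with $a=X$, $h=X^6=Y^{0.6}$ and $z=X^{1.5}\nu$. This is permitted, because $|\cA|\leq4X^{20}e^{X^2}\nu\leq(z/h)e^{h/40}$. With probability at least $1-e^{-z/16}$ we obtain a set $Z\subset S$ with $|Z|<z$ such that every $(\sigma,U)$-weak clause of $\cA$ has at most $Y^{0.6}$ variables in $S\setminus(U\cup Z)$. Since $|U\cup Z|\leq X^2\nu=Y^{0.2}\nu$, condition \textbf{Q1} shows that there are at most $s_{j-1}$ such clauses. Summing over $U$, the total failure probability is at most $\exp(O(X\ln X)\nu-X^{1.5}\nu/16)\leq\delta/2$.
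\end{proof}

\begin{lemma}\label{lem_typical}
With probability at least $1-\delta$, the extension $\sigma$ has the following property. For every elementary event of $(\pi,\sigma)$, one can delete at most $u_j$ clauses from $\varPhi$ so that the event fails.
\end{lemma}
\begin{proof}
By \textbf{Q2}, some formula $\varPsi\notin\cD(\pi)$ arises from $\varPhi$ by deleting at most $u_{j-1}$ clauses. Call $\sigma$ \emph{bad} if some elementary event of $(\pi,\sigma)$ holds for $\varPsi\setminus\varGamma$ for every set $\varGamma$ of at most $s_{j-1}$ clauses. As $u_j=u_{j-1}+s_{j-1}$, it suffices to show that $\pr[\sigma\text{ is bad}]\leq\delta$. Assume the contrary.

Every elementary event depends only on the $(\sigma,U)$-weak clauses, for a suitable set $U\subset S$ with $|U|\leq2X\nu$. For \textbf{E1} this is the given set $U$, for \textbf{E2} it is $R$, for \textbf{E3} it is $Z$, and for \textbf{E4} it is $S'$. In the last case we use that $\cD(\pi')$ depends only on the clauses that are alive at $\pi'$.

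Let $\cA\subset\varPsi$ have size at most $M(A+1)$. With probability at least $\delta/2$, the extension $\sigma$ is bad and satisfies the conclusion of Lemma~\ref{lem_overlap}. In this case take an elementary event that makes $\sigma$ bad, along with its set $U$. Deleting the $(\sigma,U)$-weak clauses of $\cA$ from $\varPsi$ does not destroy the event. Hence the set $\varPsi'$ of all $(\sigma,U)$-weak clauses of $\varPsi\setminus\cA$ belongs to $\cE(\pi,\sigma)$. If $|\varPsi'|>A$, then any $\lfloor A\rfloor+1$ of its clauses belong to $\cE(\pi,\sigma)$ because of \textbf{E1}. In either case, $\varPsi\setminus\cA$ contains a member of $\cE(\pi,\sigma)$ with at most $A+1$ clauses.

Apply this to independent extensions $\sigma_1,\ldots,\sigma_M$ in turn, where $\cA$ is the union of the subformulas found so far. With probability at least $(\delta/2)^M\geq\delta^{2M}$ we obtain pairwise disjoint subformulas $\varPsi_i\in\cE(\pi,\sigma_i)$ of $\varPsi$. By \eqref{eq_D} this means $\varPsi\in\cD(\pi)$, a contradiction.
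\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_step}]
Fix $R\subset S$ with $|R|\leq X^{0.2}\nu$. Call a clause of $\varPhi$ \emph{$R$-long} if it is alive at $\pi$ and has more than $Y^{0.6}$ variables in $S\setminus R$. An $R$-long clause becomes \emph{$R$-critical} at the first moment of stage $j$, if any, at which exactly $t$ of its literals on $S\setminus R$ are unrevealed and all its other literals on $S\setminus R$ are false. At that moment we announce these $t$ literals as a test. We do so only for the first $\lfloor2X^2\nu\rfloor$ clauses that become $R$-critical, breaking ties in a fixed order.

Apply Lemma~\ref{lem_tests} with $a=X^{0.6}$, $h=t/2$ and $z=X^{0.3}\nu$, noting that $2X^2\nu\leq(z/h)e^{h/40}$. Take the union bound over the $\exp(O(X^{0.2}\ln X)\nu)$ sets $R$. With probability at least $1-\delta$, there is for every $R$ a set $Z_R\subset S$ with $|Z_R|<X^{0.3}\nu$ that contains at least $t/2$ variables of each passing test for $R$. Assume that this is the case and that the conclusion of Lemma~\ref{lem_typical} holds. Together these events have probability at least $1-2\delta$. We show that they imply (i) and (ii).

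Let $S'=S(\pi')$ and fix $R$. The variables of $S'$ are unrevealed throughout the stage. So an $R$-critical clause has at most $t$ variables in $S'\setminus R$, and at most $t$ of its literals outside $R$ are true under $\sigma$. By Lemma~\ref{lem_typical} for \textbf{E2}, fewer than $X^2\nu+u_j\leq\lfloor2X^2\nu\rfloor$ clauses become $R$-critical. Hence each of them receives a test.

Now consider the clauses that are counted in (i). They are alive at $\pi$, since $R\subset S$. By \textbf{Q1}, at most $s_{j-1}$ of them are not $R$-long. Let $K$ be one that is $R$-long. During the stage, the number of its unrevealed literals on $S\setminus R$ drops in unit steps from more than $Y^{0.6}>t$ to at most $X^{0.6}<t$, and all the revealed ones are false. So $K$ becomes $R$-critical. All literals of $K$ outside $R$ that are true under $\sigma$ lie on $S'\setminus R$, so there are at most $X^{0.6}$ of them. Thus the test of $K$ passes, and $K$ has at least $t/2$ variables in $Z_R$.

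This means that $K$ is counted in \textbf{E3} for the set $Z=R\cup Z_R$, which has size at most $2X^{0.3}\nu$. By Lemma~\ref{lem_typical} there are fewer than $s_j/2+u_j$ such clauses. In view of \eqref{eq_u}, the total number of clauses counted in (i) is at most
\[
s_j/2+u_j+s_{j-1}\leq\big(X^{-0.2}/2+3X^{-2}\big)\nu\leq s_j .
\]
This proves (i). Condition \textbf{Q1} for $\pi'$ follows from (i) with $R\subset S'$. Condition \textbf{Q2} for $\pi'$ is the conclusion of Lemma~\ref{lem_typical} for \textbf{E4} and the set $S'$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm_fixed}}

Let $L=\ln k$ and $s=2L\nu$, and recall that now $50L^2\leq\rho\leq k$. We first show that w.h.p.\ $\vphi$ has the following two properties.
\begin{itemize}
\item[\textbf{F1}] For all $S,W\subset V$ with $|S|=\lceil40L\nu\rceil$ and $|W|\leq7L\nu$, at most $s$ clauses are such that each of their literals outside $W$ is a positive literal outside $S$.
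\item[\textbf{F2}] Every satisfying assignment sets more than $43L\nu$ variables to true.
\end{itemize}
For \textbf{F1}, give weight $1$ to the permitted literals and weight $0$ to the others. Then $G-n\leq2|W|-|S|\leq-26L\nu$. By Lemma~\ref{lem_mean}, the expected number of such clauses in $\vbin$ is at most $2k^{-25}\nu$. By \eqref{eq_chernoff}, it exceeds $s$ with probability at most $k^{-25s}=\exp(-50L^2\nu)$. There are at most $k\exp(47L^2\nu)$ pairs $(S,W)$, so \textbf{F1} holds w.h.p. For \textbf{F2}, there are at most $\exp(43L^2\nu)$ assignments to exclude, and each satisfies $\vphi$ with probability at most $e^{-\rho\nu}\leq\exp(-50L^2\nu)$.

Suppose that a solver with fixed polarity succeeds within $T$ steps on a formula with both properties. Let $S$ consist of the last $\lceil40L\nu\rceil$ variables of the final trail. Every variable that is set to true has mark $\pp$. So by \textbf{F2}, more than $s$ marks $\pp$ occur before the variables of $S$. Let $\lambda$ be the shortest prefix with more than $s$ such marks.

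By Lemmas~\ref{lem_forced} and~\ref{lem_knot} with $g=0$, there is a set $W_0$ with $|W_0|\leq2s+\nu$ such that more than $s$ clauses have all their literals outside $W_0$ false under $\lambda$. Let $W$ consist of $W_0$ and the variables with mark $\pp$ in $\lambda$. Then $|W|\leq3s+\nu+1\leq7L\nu$. A literal outside $W$ that is false under $\lambda$ belongs to a decision variable of $\lambda$. It is therefore positive and outside $S$. This contradicts \textbf{F1}.\qed

\end{document}
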